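\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbf F}
\newcommand{\I}{\mathbf I}
\newcommand{\D}{\mathcal D}
\newcommand{\J}{\mathcal J}
\newcommand{\hau}{\mathcal H}
\newcommand{\eps}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\dd}{\mathsf d}
\newcommand{\rr}{\mathsf r}
\newcommand{\An}{\mathrm{An}}
\newcommand{\Err}{\mathrm{Err}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\spt}{spt}

\begin{document}

\title[Removable singularities for all elliptic integrands]{Isolated Singularities of Stable Anisotropic Minimal Surfaces are Removable}
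\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a properly embedded surface in a punctured $3$-ball, stationary and stable for an even elliptic integrand of class $C^3$, extends smoothly across the puncture. De Rosa, Halavati and Wang obtained this when the ellipticity ratio is less than $8$, or under a condition that follows from $C^3$-pinching. We need neither hypothesis, and we assume no bound on the area, curvature or topology of the surface. The result extends to surfaces of finite index and to closed countable singular sets.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Variational constructions of minimal surfaces often give smoothness and stability only away from finitely many points. For the area functional these points can be filled in, see Gulliver--Lawson \cite{GL} and Meeks--P\'erez--Ros \cite{MPR}. The monotonicity formula bounds the density at such a point. The point therefore has zero capacity, and stability extends across it.

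We study the same question for an anisotropic energy
\[
\F(\Sigma)=\int_\Sigma F(x,\nu_\Sigma)\,d\hau^2
\]
on a $3$-manifold, where $F$ is even and elliptic. There is no monotonicity formula in this generality \cite{All74}, so the number of sheets could grow without bound as one approaches the point. De Philippis and De Rosa met such a point in their min--max construction. They expected that the equation and the stability inequality would suffice to remove it \cite[Introduction]{DD}.

The known results need an extra hypothesis on the surface or on the integrand. White \cite{White} removes the point when the total curvature is finite. De Philippis--De Rosa--Li \cite{DDL} and Jiao--Zou \cite{JZ} work with a bound on the mass ratios, supplied by special one-parameter sweepouts. De Rosa, Halavati and Wang \cite[Theorem 2.5]{DHW} treat stable surfaces under either of the conditions
\begin{equation}\label{eq:old}
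\frac{\max_\nu\lambda_{\max}\Psi(0,\nu)}{\min_\nu\lambda_{\min}\Psi(0,\nu)}<8,
\qquad\qquad \J_F|x|\ge -C .
\end{equation}
Here the puncture is at $0$, the eigenvalues are those of $\Psi=D^2_\nu F$ on $\nu^\perp$, and $\J_F$ is the Jacobi operator. De Rosa and Halavati \cite{DH} developed the second approach in ambient dimensions up to six, for integrands close to the area.

We remove these restrictions in dimension three. The precise statement is in Section~\ref{sec:main}.

\begin{thm*}[Theorem \ref{thm:main}]
For every even elliptic integrand, a properly embedded surface which is $\F$-stationary and $\F$-stable away from a point extends smoothly across that point.
\end{thm*}

Both proofs in \cite{DHW} start from a bound $|A|\le K/|x|$ on the second fundamental form. For a general integrand, the curvature estimates of \cite{All83,DD} give such a bound once the area ratios near the puncture are bounded, and this is the point at issue. We therefore bound the density without using a pointwise curvature estimate or a Bernstein theorem.

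\subsection{Organization and sketch of proofs}
Section \ref{sec:prelim} contains the setting and the results. The proof has three parts.
\begin{enumerate}
\item In Section \ref{sec:sub} we construct an explicit function $w(x,\nu)$, comparable to $|x|$, which is a subsolution of the frozen Jacobi operator. The distance between two nearby sheets is almost a Jacobi field. Its quotient by $w$ is then almost a supersolution of $\Div(w^2\Psi\nabla\,\cdot\,)$. Comparing the separation with a subsolution is the idea of \cite[Section 6]{DHW}, inspired there by Bamler--Kleiner \cite{BK}.
\item In Section \ref{sec:count} we prove an integral version of this principle that needs no curvature bound. We average a weight $g$ over nearby sheets to obtain a function $f$, so that $f/g$ counts these sheets. We show that $\log(f/g)$ is almost a subsolution when tested against $g$. The statement is modelled on Ledrappier's inequality between entropy and Lyapunov exponents \cite{Led}. The proof is a commutator estimate in the spirit of DiPerna--Lions \cite{DL}.
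\item In Section \ref{sec:remove} we take for $g$ the Green potential of a small annulus. It follows that the density grows more slowly than every power of $1/r$. Stability and Simon's monotonicity identity \cite{Sim93} improve this to finite total curvature, and the singularity is then removed as in \cite{White}.
\end{enumerate}
Four auxiliary lemmas are proved in Appendix \ref{app}.

\section{Preliminaries and main results}\label{sec:prelim}

\subsection{Setup}
As in \cite{DHW}, $M$ is a $3$-manifold with a $C^4$ metric. The integrand $F$ is positive and of class $C^3$ on $TM\setminus\{0\}$, and it is even and one-homogeneous in $\nu$. \emph{Elliptic} means that $\Psi=D^2_\nu F$ is positive definite on $\nu^\perp$. Note that $\Psi\nu=0$. Surfaces have no boundary, and \emph{smooth} means $C^2$. Higher regularity follows when the data are more regular.

The problem is local, and in a chart the metric can be absorbed into $F$. In the proofs, $\Sigma$ is thus a properly embedded $\F$-stationary surface in $B_2\setminus\{0\}\subset\R^3$. This domain is simply connected, so $\Sigma$ has a unit normal $\nu$. We view $A=\nabla\nu$ as a symmetric $3\times3$ matrix with $A\nu=0$. Stationarity reads
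\begin{equation}\label{eq:EL}
\tr(\Psi A)=\mathsf c(x,\nu):=-\sum_i\partial_{x_i}\partial_{\nu_i}F(x,\nu).
\end{equation}
Stability implies, see \cite{All83} and \cite[Section 2]{DD},
\begin{equation}\label{eq:stab}
\int_\Sigma|A|^2\phi^2\le C_0\int_\Sigma\big(|\nabla\phi|^2+\phi^2\big)\qquad\text{for all }\phi\in C^1_c(\Sigma).
\end{equation}

Let $F_0=F(0,\cdot)$ and $\Psi_0=D^2F_0$. Let $\eps$ be the $C^3$ norm of $F-F_0$ on $B_2\times\{\frac12\le|\nu|\le2\}$. A dilation makes $\eps$ as small as we wish and does not increase $C_0$. We always assume that $\eps$ is small in terms of $F_0$.

\subsection{Notation}
\begin{itemize}
\item $\rho=|x|$, $p=x\cdot\nu$, $H=\tr A$, and $\An_r=B_r\setminus B_{r/2}$.
\item $P$ is the orthogonal projection onto $\nu^\perp$, and $e_1,e_2$ is an orthonormal basis of $\nu^\perp$.
\item $\nabla$ is the gradient along $\Sigma$ and $D$ is the ambient derivative.
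\item $\Psi_0(a,b)=a\cdot\Psi_0b$, $\Psi_0[a]=\Psi_0(a,a)$, and $\langle u\rangle=(1+u^2)^{1/2}$.
\item Outside Section \ref{sec:remove}, constants $C$ depend only on $F_0$ and on their subscripts.
\end{itemize}

\subsection{Main results}\label{sec:main}

\begin{thm}\label{thm:main}
Let $F$ be any even elliptic integrand of class $C^3$. Let $\mathcal O\subset M$ be open and $x_*\in\mathcal O$. Let $\Sigma\subset\mathcal O\setminus\{x_*\}$ be a smooth properly embedded surface which is $\F$-stationary and $\F$-stable in $\mathcal O\setminus\{x_*\}$. Then $\overline\Sigma\cap\mathcal O$ is a smooth embedded surface, $\F$-stationary and $\F$-stable in $\mathcal O$.

The smoothness of $\overline\Sigma$ still holds if stability is replaced by \eqref{eq:stab} in a punctured neighborhood of $x_*$, with any constant $C_0$.
\end{thm}

\begin{corollary}\label{cor:count}
Let $\mathcal S\subset\mathcal O$ be relatively closed and countable. Let $\Sigma\subset\mathcal O\setminus\mathcal S$ be a smooth properly embedded $\F$-stationary surface of finite Morse index. Then $\overline\Sigma\cap\mathcal O$ is a smooth embedded $\F$-stationary surface.
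\end{corollary}

\begin{rmk}
In \cite{DHW}, the conditions \eqref{eq:old} enter the Simon--Smith theorem with genus bound (Theorem 2.6) and the multiparameter Almgren--Pitts theory (Remark 2.7) only through the removal of isolated points. By Theorem \ref{thm:main} they can be dropped there too. Embeddedness cannot be dropped from Theorem \ref{thm:main}, as a small minimal disk with a branch point shows.
\end{rmk}

\section{A subsolution for every integrand}\label{sec:sub}

Call a symmetric matrix $A$ \emph{admissible} at $\nu$ if $A\nu=0$ and $\tr(\Psi_0(\nu)A)=0$. Its two eigenvalues on $\nu^\perp$ then have comparable size, so
\begin{equation}\label{eq:qc}
|A|\,|Px|\le C|Ax|\qquad\text{for all }x\in\R^3 .
\end{equation}
For $e\perp\nu$ set $\D_e=e\cdot D_x+Ae\cdot D_\nu$. Write $\D_i=\D_{e_i}$ and $\D=\sum_ie_i\D_i$. For a function $w(x,\nu)$ that is one-homogeneous in $\nu$, define
\begin{equation}\label{eq:J}
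\J w=\sum_i A\Psi_0e_i\cdot\D_i(D_\nu w)+\sum_ie_i\cdot\D_i(\Psi_0D_xw).
\end{equation}
On an $F_0$-stationary surface this is the Jacobi operator applied to $w(x,\nu(x))$. We shall use only the algebraic expression \eqref{eq:J}.

Fix a smooth, even, positive, convex function $\varpi$ such that $\varpi(t)=|t|$ for $|t|\ge1$ and $\varpi''$ is nonincreasing on $[0,\infty)$. Set
\[
w(x,\nu)=a\,\varpi(p/a),\qquad a=\delta|x||\nu| .
\]

\begin{proposition}\label{prop:sub}
If $\delta=\delta(F_0)>0$ is small, then $\J w\ge0$ for all $x\neq0$, all unit vectors $\nu$ and all admissible $A$.
\end{proposition}

\begin{proof}
By homogeneity we may take $\rho=1$. Expanding \eqref{eq:J} gives
\[
\J w=\sum_{i,l}\Psi_0(e_i,e_l)\,D^2w\big((e_i,Ae_i),(e_l,Ae_l)\big)+\mathsf t\cdot D_xw,
\qquad \mathsf t=\sum_iD^3F_0(Ae_i,e_i,\cdot).
\]
Here $|\mathsf t|\le C|A|$, and $\mathsf t\cdot\nu=-\tr(\Psi_0A)=0$ by the homogeneity of $F_0$. Hence
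\[
\J p=0,\qquad \J a\ge\delta(C^{-1}-C|A|),\qquad \D p=Ax,\qquad \D a=\delta Px .
\]
With $t=p/a$, the chain rule yields
\[
\J w=(\varpi-t\varpi')\,\J a+\delta^{-1}\varpi''\,\Psi_0[Ax-t\delta Px].
\]
This vanishes for $|t|\ge1$. For $|t|<1$ we have $|Px|\ge\frac12$ and
\[
0\le\varpi-t\varpi'=\int_{|t|}^1\tau\varpi''(\tau)\,d\tau\le\varpi''(t).
\]
If $\J a\ge0$ we are done. Otherwise $|A|\ge C^{-1}$. For small $\delta$, \eqref{eq:qc} then gives $|Ax-t\delta Px|\ge|A|/C$, and $\J w\ge\varpi''\big(|A|^2/(C\delta)-C\delta|A|\big)\ge0$.
\end{proof}

We fix such a $\delta$. Then $w$ is smooth, even in $\nu$, and $\rho/C\le w\le C\rho$ for $|\nu|=1$.

\section{Counting nearby sheets}\label{sec:count}

Stability is not used in this section. Given a nonzero $\phi\in C^1_c(\Sigma\cap B_1)$, set
\[
g=\phi^2,\quad d\mu=g\,d\hau^2|_\Sigma,\quad v=\nabla\log g,\quad U=(\rho v,\rho A),\quad \mathcal E=\int(1+|U|^2)\,d\mu .
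\]
For every $C^1$ vector field $X$ along $\Sigma$, the divergence theorem gives
\begin{equation}\label{eq:div}
\int\big(\Div_\Sigma X+(v-H\nu)\cdot X\big)\,d\mu=0 .
\end{equation}
Our goal is the following inequality.

\begin{proposition}\label{prop:key}
For every $\gamma>0$ there is $\eps_\gamma>0$, depending only on $\gamma$ and $F_0$, with the following property. If $\eps\le\eps_\gamma$, then for every $\phi$ as above there is a positive $f\in C^1(\R^3\setminus\{0\})$ such that
\begin{equation}\label{eq:key}
\int w^2\,\Psi_0(v,\nabla\log f-v)\,d\mu\le\gamma\,\mathcal E
\end{equation}
and, with a constant $C_*$ depending only on $\gamma$ and $F$,
\begin{equation}\label{eq:fb}
\rho|D\log f|\le C_*,\qquad \rho^2f\le C_*\mathcal E,\qquad \int_{\An_r}\frac{d\mu}{\rho^2f}\le C_*\quad\text{for all }r>0 .
\end{equation}
\end{proposition}

Multiplying $\phi$ by a constant, we assume $\mathcal E=1$ for the rest of the section.

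\subsection{The pair measure}
The letters $s,t,\vt$ now denote numbers of the form $2^{-n}$ with $n\ge2$. We consider pairs $x,x'\in\Sigma$, and a prime marks a quantity evaluated at $x'$. We choose the sign of $\nu'$, and with it that of $A'$, so that $\nu\cdot\nu'\ge0$. Equation \eqref{eq:EL} holds for either sign because $F$ is even. Put
\[
y=x'-x,\qquad\theta=\nu'-\nu,\qquad \dd=\dd_s=(s^2\rho'^2+|y|^2)^{1/2},\qquad \ell=\frac{\dd}{s\rho'}\ge1 .
\]
Note that $s\rho\le2\dd$. Define
\[
N_s=(s\rho')^{18}\dd^{-20},\qquad m_s(x)=\int N_s\,d\mu(x'),\qquad d\pi_s=\frac{N_s}{m_s(x)}\,d\mu(x)\,d\mu(x').
\]
The first marginal of $\pi_s$ is $\mu$. We measure the tilt between nearby sheets by
\[
E(s)=\int\frac{\rho^2|\theta|^2}{\dd^2}\,d\pi_s .
\]
The part of $U$ of size about $1/t$ is measured by
\[
\beta(t)=\int\min\{|U|/t,\ t|U|^3\}\,d\mu,\qquad\text{and we set}\qquad \mathcal B(s)=s+\sum_{s\le t\le\sqrt s}\beta(t).
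\]
Summing a geometric series pointwise, we find
\begin{equation}\label{eq:sum}
\sum_t\beta(t)\le C .
\end{equation}

\begin{lemma}\label{lem:pair}
The following hold.
\begin{enumerate}
\item For every $x'\ne0$ we have $\int\ell^{10}N_s\,m_s^{-1}\,d\mu(x)\le C$. In particular, the second marginal of $\ell^{10}\pi_s$ is at most $C\mu$, and $\pi_s(\ell\ge s^{-1/2})\le Cs^5$.
\item $m_{\vt s}/m_s\le C+\mathsf R$, where $\mathsf R\ge0$ and $\int\mathsf R\,d\mu\le C_\vt s^2\beta(s)$.
\item If $c>0$ and $s$ is small in terms of $c$, then $\int_{\{|\theta|\ge c\}}\rho^2\dd^{-2}\,d\pi_s\le C_c\,\mathcal B(s)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Partition $\R^3\setminus\{0\}$ into cubes $Q$ whose diameter is comparable to, and at most, $s\operatorname{dist}(Q,0)$. On $Q$ we have $m_s\ge\mu(Q)/(Cs^2\rho^2)$, and $\ell$ varies by a bounded factor. So the integral is at most $C\int_{\R^3}(\rho/\rho')^2\ell^{-10}(s\rho)^{-3}dx\le C$.

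(2) By \eqref{eq:div}, $\mu$ is a rectifiable varifold with mean curvature vector $v-H\nu$. For $\vt s\rho\le\tau\le s\rho$, the Euclidean monotonicity formula \cite[\S17]{Sim83} gives
\[
\tau^{-2}\mu(B_\tau(x))\le C(s\rho)^{-2}\int_{B_{s\rho}(x)}(1+s|U'|/\vt)\,d\mu' .
\]
Outside $B_{s\rho}(x)$ we have $N_{\vt s}\le CN_s$. Summing over dyadic $\tau$, we obtain $m_{\vt s}\le C\int(1+s|U'|/\vt)N_s\,d\mu'$. Now use (1) and the inequality
\[
s|U|/\vt\le1+\vt^{-3}s^2\min\{|U|/s,\ s|U|^3\}.
\]

(3) By (1), the pairs with $\ell\ge s^{-1/2}$ contribute at most $Cs^3$. Every other pair satisfies $t\le s\ell<2t$ for some $t\in[s,\sqrt s]$, and then $\rho/\dd\le C/t$. Fix $t$. Cover $\R^3\setminus\{0\}$ by balls $B_{8t|x_0|}(x_0)$ of bounded overlap, so that each such pair lies in one ball. Apply Lemma \ref{lem:cross} to each ball, and let $\mathcal Z$ be the union of the exceptional sets. Then $\mu(\mathcal Z)\le C_ct^2\beta(t)$, and each such pair with $|\theta|\ge c$ has a point in $\mathcal Z$. Both marginals of $\pi_s$ are at most $C\mu$, so these pairs contribute at most $C_c\beta(t)$.
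\end{proof}

\subsection{Kernels and error terms}
Fix $s$ and $\vt$. A \emph{kernel of order $n$} is a smooth scalar or tensor valued function $\Phi(x,\nu,y)$, positively homogeneous in $(x,y)$, such that for $\rho=1$
\[
|D_{x,\nu}^{\,i}D_y^{\,l}\Phi|\le C_{\vt,i,l}\;s^{18}(s+|y|)^{-20-n-l}\qquad\text{for all }i,l\ge0 .
\]
All formulas below are compatible with dilations, so we may estimate them at $\rho=1$. We write $z=y\cdot\nu$ and
\[
[\Phi](x,\nu,z)=\int_{\nu^\perp}\Phi(x,\nu,z\nu+\xi)\,d\xi .
\]

Let $\psi_0\ge0$ be a smooth radial function on the plane, with integral one and support in the unit disk. Set
\[
u=\frac z{sw},\qquad k(u)=\big(1+\vt\,\varpi(u/\vt)\big)^{-18},\qquad
\psi=\frac1{(s\rho\langle u\rangle)^2}\,\psi_0\Big(\frac{y-zD_\nu w/w}{s\rho\langle u\rangle}\Big).
\]
The argument of $\psi_0$ lies in $\nu^\perp$, and
\begin{equation}\label{eq:mom}
[\psi]=1,\qquad[\psi y]=zD_\nu w/w .
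\end{equation}
On $\spt\psi$, the quantities $s\rho+|y|$ and $s\rho\langle u\rangle$ are comparable. Hence $k\psi$ is a kernel of order $0$, and $\psi[\Phi]$ has the same order as $\Phi$. Dots denote derivatives of $k$. Since $k=(1+|u|)^{-18}$ for $|u|\ge\vt$, we have
\begin{equation}\label{eq:k}
u\dot k\le0,\qquad \ddot k-\frac{37}{36}\,\frac{\dot k^2}{k}\ge\frac k{\langle u\rangle^2}-\frac C\vt\mathbf 1_{\{|u|\le\vt\}} .
\end{equation}

Let $K_0=(s\rho)^{18}(s^2\rho^2+|y|^2)^{-10}$, so that $[K_0]\le Ck$. For a small $\gamma_0=\gamma_0(F_0)>0$, the kernel $K=k\psi+\gamma_0(K_0-\psi[K_0])$ has order $0$, is even in $\nu$, and satisfies
\[
[K]=k,\qquad \tfrac{99}{100}k\psi+\gamma_0K_0\le K\le CK_0 .
\]
With $K'=K(x',\nu',y)$, define
\[
f(x)=\int K'\,d\mu(x'),\qquad b=\nabla\log f,\qquad \I(Q)=\iint\frac Q{f(x)}\,d\mu(x)\,d\mu(x').
\]
Then $m_s/C\le f\le Cm_s$. Moreover \eqref{eq:fb} holds with a constant $C_{\vt,s}$. Indeed, $|D_yK'|\le C_\vt N_s/\dd$ and $\rho^2N_s\le4s^{-2}$ everywhere, while $\rho^2N_s\ge s^{18}/C$ on $\An_r\times\An_r$.

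Let $\chi=\chi_0(|\theta|)\chi_0(|y|/\rho)$, where $\chi_0$ is a smooth cutoff equal to $1$ on $[0,c_1]$ and to $0$ on $[2c_1,\infty)$. We take $c_1=c_1(F_0,\vt)\le\frac14$ so small that $K\le\frac{101}{100}K'$ on $\spt\chi$. Then
\begin{equation}\label{eq:dom}
\chi k\psi\le\tfrac{37}{36}K' .
\end{equation}

The field $U$ is controlled only in $L^2$, and we shall replace it by a Lipschitz field. Give $(\overline B_1\setminus\{0\})\times\mathbb S^2$ the metric $\rho^{-2}|dx|^2+|d\nu|^2$. Let $\mathcal C_j$ be the set of maps $\bar U=(\rho\bar v,\rho\bar A)$ on this space with supremum and Lipschitz constant at most $j$, such that $\bar v\perp\nu$ is even in $\nu$, and $\bar A$ is admissible and odd in $\nu$. For now we fix any
\[
0\le j\le1/s,\qquad \bar U\in\mathcal C_j\quad\text{with}\quad\|\bar U\|_{L^2(\mu)}\le1 .
\]

We use two kinds of auxiliary fields, both with squared $L^2(\mu)$ norm at most $C_\vt(1+E(s))$.
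\begin{itemize}
\item A \emph{controlled field} is a tangent field $e$ on $\Sigma$ with this bound and with $|e|\le C_\vt/s$.
\item A \emph{test field} is a map $\Xi(x,\nu)$ with this bound, with the same values and parity as $\bar U$ but without the trace condition, whose supremum and modulus of continuity are bounded in terms of $F,\vt,s$ only.
\end{itemize}
Let $\Delta$ be the largest value of $|\int(U-\bar U)\cdot\Xi\,d\mu|$ over the finitely many test fields that occur below. Let $\omega$ be a nondecreasing modulus of continuity for $D^3F$ with $\min\{\tau,1\}\le\omega(\tau)\le C$. Put
\begin{gather*}
h=1+\frac{\rho|\theta|}{\dd}+|\bar U|+|\bar U'|,\qquad
\rr=(|\theta|+\eps)h+(1+j)^2\,\omega(|\theta|+\dd/\rho),\\
\Err=\Delta+(1+E(s))^{1/2}\|\rr\|_{L^2(\pi_s)} .
\end{gather*}
We write $X\simeq Y$ if $|X-Y|\le C_\vt\Err$. Directly from the definitions,
\begin{equation}\label{eq:r}
\begin{aligned}
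h\,|y|/\rho+|\bar U'-\bar U|+\omega(|\theta|)|\bar U'|&\le C\rr&&\text{on }\spt\chi,\\
\rho/\dd\le C_\vt h\quad\text{and}\quad h&\le C_\vt\rr&&\text{where }\chi\neq1 .
\end{aligned}
\end{equation}

The next two rules, in which $e$ is a controlled field, dispose of all errors.

\smallskip
\noindent\textbf{(R1)} \emph{If $|Q|\le C_\vt N_s(h+|e|)\rr$, then $\I(Q)\simeq0$.}

This is the Cauchy--Schwarz inequality, since $\|h+|e|\|^2_{L^2(\pi_s)}\le C_\vt(1+E(s))$.

\smallskip
\noindent\textbf{(R2)} \emph{If $|a|\le C_\vt N_sh$, then $\I(a\cdot U)\simeq\I(a\cdot\bar U)$. If $|a|\le C_\vt\ell N_s(h+|e|)$, then $\I(a\cdot U')\simeq\I(a\cdot\bar U')$. Here $a/N_s$ must be continuous in $(x,\nu)$ in the first case, and $a/(\ell N_s)$ in $(x',\nu')$ in the second, with a modulus depending only on $F,\vt,s$.}

Indeed, $f^{-1}\int a\,d\mu'$ and $\int af^{-1}d\mu$ define test fields. Their bounds follow from Cauchy--Schwarz and Lemma \ref{lem:pair}(1). Their continuity follows because $\log\ell$, $\log N_s$ and $\log f$ are $C_\vt/s$-Lipschitz. The continuity requirement is met whenever we use (R2): the coefficient will depend on the variable in question only through $y$, the normals, $\chi$, kernels, and derivatives of $F$ of order at most three.

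\subsection{Averaging along the sheets}
From now on $\J$ is formed with $\bar A=\bar A(x,\nu)$. We extend $\D$ to functions of $(x,\nu,y)$ by
\[
\D_e=e\cdot D_x+\bar Ae\cdot D_\nu-(e\cdot\theta)\,\nu\cdot D_y,
\qquad\text{and we set}\qquad\eta:=\D z=\bar Ay-P\theta .
\]
Substituting $P\theta=\bar Ay-\eta$, we regard expressions such as $\D\Phi$ as polynomials in $\eta$ and $\bar U$. We apply $[\,\cdot\,]$ to their coefficients. With this convention,
\begin{equation}\label{eq:comm}
[\D\Phi]=\D[\Phi].
\end{equation}
To see this, write $[\Phi]=\int\Phi\,\delta_0(y\cdot\nu-z)\,dy$, with $\delta_0$ the Dirac mass. For fixed $z$, its derivative in $\nu$ in the direction $\bar Ae$ is $[\bar Ae\cdot D_\nu\Phi-(\bar Ae\cdot y)\,\nu\cdot D_y\Phi]$. Adding $e\cdot D_x[\Phi]+(\eta\cdot e)\,\partial_z[\Phi]$ gives $[\D_e\Phi]$.

\begin{lemma}\label{lem:avg}
Let $e$ be a controlled field. Let $Q$ be a polynomial of degree at most two in $(\eta,\bar U,e)$, at most linear in $e$. Suppose that the coefficient of each monomial of degree $n$ in $\eta$ is a kernel of order $n$. Then $\I(\chi Q)\simeq\I(\chi\psi[Q])$.
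\end{lemma}

\begin{proof}
Let $\Pi$ be a monomial, with coefficient $\Phi$ of order $n$. By Lemma \ref{lem:prim}, $\Phi-\psi[\Phi]=\Div_yY$ for a kernel $Y\perp\nu$ of order $n-1$. Apply \eqref{eq:div} in the variable $x'$ to $\chi\Pi Y$:
\[
\I(\chi\Pi\Div_yY)=\I\Big(\chi\Pi\,\nu'\cdot(D_yY)\nu'-\chi Y\cdot\nabla'\Pi-\Pi Y\cdot\big(\nabla'\chi+\chi(v'-H'\nu')\big)\Big).
\]
At $\rho=1$ we have $|\eta|\le C\dd h$ on $\spt\chi$. Therefore
\[
|\Pi|\big(|D_yY|+|Y|/\dd\big)\le C_\vt N_sh(h+|e|),\qquad |Y||D_\eta\Pi|\le C_\vt N_s(h+|e|).
\]
Since $Y\perp\nu$, we have $|\nu'\cdot(D_yY)\nu'|\le|\theta||D_yY|$, and (R1) applies to the first term. In the second term, the derivative of $\eta$ along $P'Y$ is $\bar AP'Y-PA'Y$. After (R2) replaces $A'$ by $\bar A'$, this is at most $C|Y|\rr$, and (R1) applies.

The last term is affine in $U'$. We have $\dd h\le|\theta|+(1+2j)\dd\le C\ell$, so (R2) replaces $U'$ by $\bar U'$. Then (R1) applies, because $\dd h(1+|\bar U'|)\le C\rr$ on $\spt\chi$.
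\end{proof}

Define
\[
\Omega(x)=\frac1{f(x)}\int\chi\psi\,\dot k\,\D u\,d\mu',\qquad q=w^2\Psi_0[\D u],
\qquad\text{where}\quad w\,\D u=\frac\eta s-u\,\D w .
\]
The integrand is at most $C_\vt N_sh/\rho$, so $\rho\,\Omega$ is a controlled field.

\begin{lemma}\label{lem:id}
The field $\rho b$ is controlled. For every controlled field $e$,
\begin{equation}\label{eq:id1}
\int\rho\,e\cdot b\,d\mu\simeq\int\rho\,e\cdot(\bar v+\Omega)\,d\mu .
\end{equation}
Moreover,
\begin{equation}\label{eq:id2}
\int w^2\Psi_0(\bar v-\Omega,\Omega)\,d\mu+\I\big(\chi\psi\,(\ddot k\,q-u\dot k\,w\J w)\big)\simeq0 .
\end{equation}
\end{lemma}

\begin{proof}
For $e\perp\nu$, let $\hat\nabla_e=\nabla_e+\nabla'_{P'e}$ be the derivative that moves both points along $\Sigma$. Then
\[
\hat\nabla_e\nu=Ae,\qquad\hat\nabla_e\nu'=A'e,\qquad\hat\nabla_ey=-(e\cdot\theta)\nu' .
\]

\noindent\textbf{Step 1: the gradient of $f$.} By \eqref{eq:div} in the variable $x'$,
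\[
\nabla_ef=\int\Big((1-\chi)\nabla_eK'+K'e\cdot\nabla'\chi+\chi\hat\nabla_eK'+\chi K'(v'-H'\nu')\cdot e\Big)\,d\mu' .
\]
By \eqref{eq:r}, the integrand is at most $C_\vt N_s(h+|U'|)|e|/\rho$. As also $\rho|b|\le C_\vt/s$, the field $\rho b$ is controlled.

Now replace $U'$ by $\bar U'$ using (R2). By \eqref{eq:r} and (R1) we may then discard the first two terms and the term with $\nu'\cdot e=\theta\cdot e$. For the same reason we may replace $\hat\nabla_eK'$ by $\D_eK$, and $\chi K'\bar v'$ by $K'\bar v$. Thus
\[
\int\rho\,e\cdot b\,d\mu\simeq\I(\chi\rho\,\D_eK)+\int\rho\,e\cdot\bar v\,d\mu .
\]
By \eqref{eq:comm}, $[\D K]=\dot k\,\D u$. Lemma \ref{lem:avg} now gives \eqref{eq:id1}.

\medskip
\noindent\textbf{Step 2: the equation for a pair of sheets.} Equation \eqref{eq:EL} at both points gives the exact identity
\begin{equation}\label{eq:pair}
\sum_ie_i\cdot\hat\nabla_{e_i}(\Psi\theta)=\sum_ie_i\cdot(\nabla_{e_i}\Psi)\theta-\tr\big((\Psi'-\Psi)A'\big)+\mathsf c'-\mathsf c .
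\end{equation}
The right side is affine in $(A,A')$, with coefficients $O(|\theta|+|y|)$. Suppose that $A,A'$ are replaced by $\bar A,\bar A'$. The leading parts of its first two terms are then $\pm\sum_iD^3_\nu F(\bar Ae_i,e_i,\theta)$, and they cancel. At $\rho=1$, what remains is at most
\begin{equation}\label{eq:rem}
C|\theta|\big(|\bar U'-\bar U|+\omega(|\theta|)|\bar U'|+\eps\big)+C\eps|y|(1+|\bar U'|)\le C\dd\,h\,\rr\qquad\text{on }\spt\chi .
\end{equation}

Put $\kappa=\dot k/s$. Then $\Phi=-\kappa w\psi$ is a kernel of order $1$, and $X=-\kappa z\psi D_xw$ is a kernel of order $0$. Define
\[
Z=\Phi\Psi\theta+\Psi X,\qquad \mathbf Z(x)=\frac1{f(x)}\int\chi Z\,d\mu' .
\]
The field $\mathbf Z/\rho$ is controlled. We apply \eqref{eq:div} to $\mathbf Z$, and then in the variable $x'$ to $\chi Z$:
\[
\int b\cdot\mathbf Z\,d\mu=\I\Big(\sum_ie_i\cdot\hat\nabla_{e_i}(\chi Z)+\chi(v+v'-H'\nu')\cdot Z\Big).
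\]
Expand the derivative and insert \eqref{eq:pair}. The integrand becomes affine in $(U,U')$, and the coefficients of $U$ and $U'$ are at most $C_\vt N_sh$. By (R2) we may replace $(U,U')$ by $(\bar U,\bar U')$.

By \eqref{eq:rem}, \eqref{eq:r} and (R1), we may now discard the term coming from \eqref{eq:pair}, the derivatives of $\chi$, and the term with $\nu'\cdot Z=\theta\cdot Z$. In the remaining terms we may replace $\hat\nabla$ by $\D$, $\Psi$ by $\Psi_0$, and $\bar v'$ by $\bar v$. We arrive at
\[
\int b\cdot\mathbf Z\,d\mu\simeq\I(\chi Q_0)+2\int\bar v\cdot\mathbf Z\,d\mu,
\qquad Q_0=\Psi_0(\theta,\D\Phi)+\sum_ie_i\cdot\D_i(\Psi_0X).
\]
By \eqref{eq:id1} with $e=\mathbf Z/\rho$, this says
\begin{equation}\label{eq:id3}
\int(\bar v-\Omega)\cdot\mathbf Z\,d\mu+\I(\chi Q_0)\simeq0 .
\end{equation}

\noindent\textbf{Step 3: the plane integrals.} By \eqref{eq:mom},
\[
[\Phi]=-\kappa w,\qquad[\Phi y]=-\kappa zD_\nu w,\qquad[X]=-\kappa zD_xw .
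\]
Since $\D w=PD_xw+\bar AD_\nu w$, it follows that
\[
[\Phi\Psi_0\theta+\Psi_0X]=\kappa\Psi_0(w\eta-z\D w)=w^2\Psi_0\,\dot k\,\D u .
\]
By (R1) and Lemma \ref{lem:avg} with $e=\rho(\bar v-\Omega)$, the first term of \eqref{eq:id3} is therefore equivalent to the first term of \eqref{eq:id2}.

Next, $\D_iy$ is parallel to $\nu$ and $\bar A\nu=0$, so $(\D_i\Phi)\bar Ay=\bar A\,\D_i(\Phi y)$. Using \eqref{eq:comm}, \eqref{eq:J} and $\D z=\eta$, we compute
\begin{align*}
[Q_0]&=\Psi_0(\eta,\D(\kappa w))-\sum_i\bar A\Psi_0e_i\cdot\D_i(\kappa zD_\nu w)-\sum_ie_i\cdot\D_i(\kappa z\Psi_0D_xw)\\
&=\Psi_0(\eta,\D(\kappa w))-\Psi_0(\D w,\D(\kappa z))-\kappa z\J w\\
&=\Psi_0(w\eta-z\D w,\D\kappa)-\kappa z\J w
=\ddot k\,q-u\dot k\,w\J w .
\end{align*}
Another use of Lemma \ref{lem:avg} turns \eqref{eq:id3} into \eqref{eq:id2}.
\end{proof}

\begin{lemma}\label{lem:ineq}
With a constant $C$ independent of $\vt$,
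\[
\int w^2\Psi_0(\bar v,\Omega)\,d\mu+\I\big(\chi\psi k\langle u\rangle^{-2}q\big)\le C\vt\big(1+E(\vt s)\big)+C_\vt\big(\beta(s)+\Err\big).
\]
\end{lemma}

\begin{proof}
By Cauchy--Schwarz and \eqref{eq:dom},
\[
\int w^2\Psi_0[\Omega]\,d\mu\le\tfrac{37}{36}\,\I(\chi\psi\,\dot k^2q/k).
\]
Insert this in \eqref{eq:id2}, and use \eqref{eq:k} and Proposition \ref{prop:sub}. The left side of the asserted inequality is then at most $C\vt^{-1}\I(\chi\psi\lambda q)+C_\vt\Err$. Here $\lambda=\lambda_0(u/\vt)$, for a smooth $\lambda_0$ with $\mathbf 1_{[-1,1]}\le\lambda_0\le\mathbf 1_{[-2,2]}$.

Let $\psi^\vt=(\vt s\rho)^{-2}\psi_0\big(Py/(\vt s\rho)\big)$. Since $[\psi^\vt]=1$, Lemma \ref{lem:avg} gives $\I(\chi\psi\lambda q)\simeq\I(\chi\psi^\vt\lambda q)$. On the support of $\psi^\vt\lambda$ we have $|y|\le C\vt s\rho$, so
\[
\chi\psi^\vt\lambda q\le C\vt^2N_{\vt s}\big(1+|\bar U|^2+\rho^2|\theta|^2\dd_{\vt s}^{-2}\big).
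\]
Let $\mathsf q(x)$ be the mean of the last factor with respect to $N_{\vt s}\,d\mu'/m_{\vt s}(x)$. Then $\int\mathsf q\,d\mu\le2+E(\vt s)$ and $\mathsf q\le C(\vt s)^{-2}$. By Lemma \ref{lem:pair}(2),
\[
\I(\chi\psi^\vt\lambda q)\le C\vt^2\int\mathsf q\,\frac{m_{\vt s}}{m_s}\,d\mu\le C\vt^2\big(1+E(\vt s)\big)+C_\vt\beta(s).\qedhere
\]
\end{proof}

\subsection{The choice of scale: proof of Proposition \ref{prop:key}}
We apply Lemma \ref{lem:ineq} twice. The first application bounds the tilt.

\begin{lemma}\label{lem:tilt}
If $\eps$ and $s$ are small in terms of $F_0$, then $E(s)\le C$.
\end{lemma}

\begin{proof}
Take $j=0$ and $\bar U=0$, so that $\eta=-P\theta$ and $\Delta\le C_\vt(1+E(s))^{1/2}$. Splitting according to whether $|\theta|<c$, Lemma \ref{lem:pair}(3) and \eqref{eq:sum} give $\|\rr\|^2_{L^2(\pi_s)}\le C(c+\eps)^2E(s)+C_c$.

Let $Q=\rho^2|\eta|^2K_0/(s^2\rho^2+|y|^2)$. By \eqref{eq:r} and (R1), $E(s)\le C\,\I(\chi Q)+C_\vt\Err$. Also
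\[
[Q]\le Ck\langle u\rangle^{-2}|\eta|^2/s^2\le Ck\langle u\rangle^{-2}q+Ck .
\]
Lemmas \ref{lem:avg} and \ref{lem:ineq}, with \eqref{eq:dom}, therefore give
\[
E(s)\le C\vt E(\vt s)+C_\vt(c+\eps)E(s)+C_{\vt,c}(1+E(s))^{1/2}.
\]
Choose first $\vt$, and then $c$ and $\eps$, small. We obtain $E(s)\le\frac12E(\vt s)+C$ for all small $s$. Since $\Sigma$ is embedded and $\spt\phi$ is compact, $|\theta|/|y|$ is bounded on $\spt\phi\times\spt\phi$. So $\sup_sE(s)$ is finite, and iteration proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:key}]
Let $\vt,c,\gamma_1$ be small numbers, to be chosen at the end. On the set $\{\ell\le s^{-1/2}\}$ we have $\dd/\rho\le C\sqrt s$. By Lemma \ref{lem:tilt}, the integral of $|\theta|^2$ over this set is at most $Cs$. Its complement has $\pi_s$-measure at most $Cs^5$. Together with Lemma \ref{lem:pair}(3), this shows that
\[
\|\rr\|^2_{L^2(\pi_s)}\le C(c+\eps)^2+C_c\,\mathcal B(s)+o_j(1),
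\]
where $o_j(1)\to0$ as $s\to0$, at a rate depending only on $F$ and $j$.

For each $j\ge1$ we choose a finite set $\mathcal S_j$ of scales, independently of $\Sigma$ and $\phi$. We require every $s\in\mathcal S_j$ to be so small that the preceding estimates apply, that $s\le1/j$, and that $o_j(1)\le\gamma_1$. We also require that $\mathcal B(s)\le\gamma_1$ for at least one $s\in\mathcal S_j$. By \eqref{eq:sum}, this holds if $\mathcal S_j$ contains sufficiently many small scales with disjoint intervals $[s,\sqrt s]$.

Consider all possible test fields at the scales in $\mathcal S_j$. They are uniformly bounded and uniformly equicontinuous. Let $\Xi_0$ be the orthogonal projection of such a field $\Xi$ onto the pairs that satisfy the trace condition. Then $\bar U\cdot(\Xi-\Xi_0)=0$, and \eqref{eq:EL} gives $|U\cdot(\Xi-\Xi_0)|\le C\eps(1+|U|)|\Xi|$. By mollifying and projecting, $\Xi_0$ is uniformly within $\gamma_1$ of an element of $\mathcal C_{\Lambda(j)}$, where $\Lambda(j)$ does not depend on $\Sigma$ or $\phi$.

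Lemma \ref{lem:reg} now provides $j\le j_0(\gamma_1,\Lambda)$ and $\bar U\in\mathcal C_j$ such that $\Delta\le C_\vt(\gamma_1+\eps)$ at every scale in $\mathcal S_j$. Fix $s\in\mathcal S_j$ with $\mathcal B(s)\le\gamma_1$. Then
\[
\beta(s)+\Err\le C_\vt\big(c+\eps+C_c\sqrt{\gamma_1}\big).
\]
Both $(\rho^{-1}w^2\Psi_0D\log f,0)$ and $(\rho^{-1}w^2\Psi_0\bar v,0)$ are test fields. Hence, using \eqref{eq:id1},
\begin{gather*}
\int w^2\Psi_0(v,b)\,d\mu\simeq\int w^2\Psi_0(\bar v,b)\,d\mu\simeq\int w^2\Psi_0[\bar v]\,d\mu+\int w^2\Psi_0(\bar v,\Omega)\,d\mu,\\
\int w^2\Psi_0[\bar v]\,d\mu\le\int w^2\big(\Psi_0[v]-2\Psi_0(\bar v,v-\bar v)\big)\,d\mu\simeq\int w^2\Psi_0[v]\,d\mu .
\end{gather*}
By Lemmas \ref{lem:ineq} and \ref{lem:tilt}, the left side of \eqref{eq:key} is at most $C\vt+C_\vt(c+\eps+C_c\sqrt{\gamma_1})$. We make this less than $\gamma$ by choosing $\vt$, then $c$ and $\eps_\gamma$, and finally $\gamma_1$. The scale $s$ lies in a finite set that depends only on $\gamma$ and $F$, so \eqref{eq:fb} holds with a uniform constant.
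\end{proof}

\section{Removing the singularity}\label{sec:remove}

We now assume \eqref{eq:stab}, and we write $\Theta(r)=r^{-2}\hau^2(\Sigma\cap\An_r)$. In this section constants $C$ may depend on $\Sigma$ and $F$, but never on $r$. Constants $C_1$ depend only on $F_0$ and $C_0$.

\subsection{Subpolynomial growth of the density}

\begin{proposition}\label{prop:subpoly}
For every $\gamma>0$ we have $\Theta(r)=O(r^{-\gamma})$ as $r\to0$.
\end{proposition}

\begin{proof}
Fix $\gamma$ and dilate so that $\eps\le\eps_\gamma$. In this proof $C$ may also depend on $\gamma$. Let $r<\frac14$ satisfy $\Theta(r)\ge1$, and put $T=\log(1/r)$. Let $\sigma$ be the area measure of $\Sigma\cap\An_r$, normalized to have mass one.

\medskip
\noindent\textbf{Step 1: the Green potential.} Let $\Sigma_1=\Sigma\cap B_{3/2}$ and $O=\Sigma_1\setminus B_{1/2}$. Consider the Hilbert space of functions $\varphi$ with $\varphi,\rho\nabla\varphi\in L^2(\Sigma_1)$. By Lemma \ref{lem:hardy}, it contains the constants, and the bilinear form on the left of \eqref{eq:G} is coercive. So there is a function $G$ in this space such that
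\begin{equation}\label{eq:G}
\int_{\Sigma_1}w^2\Psi_0(\nabla G,\nabla\varphi)+\int_OG\varphi=\int\varphi\,d\sigma\qquad\text{for all }\varphi .
\end{equation}
By elliptic regularity $G$ is $C^1$. Testing with $\min\{G,0\}$, with $1$ and with $G$, we find
\[
G\ge0,\qquad\int_OG=1,\qquad\int G\,d\sigma\le\frac C{\hau^2(\Sigma\cap\An_r)}\le Cr^{-2}.
\]
Put $\hat G=1+G$. Testing with $\log\hat G$ and using Jensen's inequality, we get
\begin{equation}\label{eq:fisher}
\int_{\Sigma_1}\rho^2\frac{|\nabla G|^2}{\hat G}\le C_1T+C .
\end{equation}
Since $\int_OG=1$, interior estimates give $G\le C$ on the compact set $\Sigma\cap\{\frac58\le\rho\le\frac34\}$. The Caccioppoli inequality for \eqref{eq:G} then gives $\int_{\Sigma_1\setminus B_{3/4}}|\nabla G|^2\le C$.

\medskip
\noindent\textbf{Step 2: the weight.} Let $\zeta$ be a radial cutoff with $\rho|D\zeta|\le C_1$, compactly supported in $B_1\setminus\{0\}$, and equal to $1$ on $\{\tau\le\rho\le\frac34\}$. If $\tau<r/2$ is small enough, Step 1 gives
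\begin{equation}\label{eq:cut}
\int_{\Sigma_1\cap\{\zeta\ne1\}}\big(\hat G+\rho^2|\nabla G|^2\big)\le C .
\end{equation}
Take $\phi=\zeta\hat G^{1/2}$. We apply \eqref{eq:stab} to $\rho\phi$, and use Lemma \ref{lem:hardy}, \eqref{eq:fisher} and \eqref{eq:cut}:
\[
\mathcal E\le C_1\int_\Sigma\rho^2|\nabla\phi|^2\le C_1T+C .
\]
Let $f$ be given by Proposition \ref{prop:key}, and set $L=\log(f/\hat G)$. On $\{\zeta=1\}$, the integrand of \eqref{eq:key} with respect to area is $w^2\Psi_0(\nabla G,\nabla L)$. Elsewhere, both expressions are at most $C(\hat G+\rho^2|\nabla G|^2)$ in absolute value, by \eqref{eq:fb}. Hence
\[
\int_{\Sigma_1}w^2\Psi_0(\nabla G,\nabla L)\le C_1\gamma T+C .
\]

\noindent\textbf{Step 3: conclusion.} Since $\rho\nabla L\in L^2(\Sigma_1)$, we can test \eqref{eq:G} with truncations of $L$ and pass to the limit. On $O$ we have $L\le\log(C\mathcal E)$ by \eqref{eq:fb}. Therefore
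\[
\int L\,d\sigma\le C_1\gamma T+\log T+C .
\]
On the other hand, Jensen's inequality and \eqref{eq:fb} give
\[
\int L\,d\sigma\ge-\log\int\frac{\hat G}f\,d\sigma\ge\log\Theta(r)-\log C_* .
\]
Thus $\Theta(r)\le Cr^{-C_1\gamma}\log(1/r)$. As $C_1$ does not depend on $\gamma$, the proposition follows.
\end{proof}

\subsection{The density bound: proof of Theorem \ref{thm:main}}

\begin{proposition}\label{prop:ftc}
We have $\sup_{r\le1/2}\Theta(r)<\infty$ and $\int_{\Sigma\cap B_{1/2}}\big(|A|^2+p^2/\rho^4\big)<\infty$.
\end{proposition}

\begin{proof}
Let $I(r)=\int_{\Sigma\cap(B_1\setminus B_r)}|A|^2$. Let $\zeta(\rho)$ vanish for $\rho\le r/4$ and for $\rho\ge1$, equal $1$ on $[r,\frac12]$, and be linear in between. The Euclidean first variation formula for the field $\zeta x/\rho^2$ reads
\[
\int_\Sigma\Big(\zeta'\,\frac{|\nabla\rho|^2}\rho+2\zeta\frac{p^2}{\rho^4}\Big)=\int_\Sigma\zeta H\frac p{\rho^2}\le\int_\Sigma\zeta\Big(\frac{p^2}{\rho^4}+\frac{H^2}4\Big).
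\]
Since $|\nabla\rho|^2+p^2/\rho^2=1$, we deduce
\begin{equation}\label{eq:simon}
\Theta(r)+\int_{\Sigma\cap(B_{1/2}\setminus B_r)}\frac{p^2}{\rho^4}\le C+CI(r/4).
\end{equation}
Now apply \eqref{eq:stab} with a logarithmic cutoff between the radii $2^{-n}r$ and $r$:
\[
I(r)\le C+\frac C{n^2}\sum_{i=0}^{n-1}\Theta(2^{-i}r)\le C+\frac CnI(2^{-n-2}r).
\]
The first inequality with $n=1$, and Proposition \ref{prop:subpoly}, show that $I(r)=O(r^{-\gamma})$ for every $\gamma>0$. For a fixed large $n$, the second gives $I(r)\le C+\frac12I(2^{-n-2}r)$. We iterate this and take $\gamma<1/(n+2)$, so that the remainder tends to zero. Hence $I$ is bounded, and \eqref{eq:simon} completes the proof.
\end{proof}

The last step is White's removable singularity theorem for surfaces of finite total curvature \cite{White}. We include a short argument for our situation.

\begin{proof}[Proof of Theorem \ref{thm:main}]
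We may assume $0\in\overline\Sigma$. First, $\rho|A|\to0$ as $x\to0$. If not, point selection and rescaling produce graphs of bounded curvature, with curvature bounded below at the center and total curvature tending to zero. This contradicts the Schauder estimates for \eqref{eq:EL}. It follows that $|\nabla(p/\rho)|\le C/\rho$, and Proposition \ref{prop:ftc} then gives $p/\rho\to0$.

Near $0$, therefore, $\Sigma$ is a finite union of annuli. Each annulus $S$ meets every small sphere $\partial B_r$ transversally in a simple closed curve $\Gamma_r$. The curves $\Gamma_r/r$ have bounded length, and their geodesic curvature tends to zero. So they are $C^1$-close to great circles, traversed once because they are simple. In particular, the length of $\nu(\Gamma_r)$ tends to zero.

Equation \eqref{eq:EL} implies $|A|^2\le C(1-\det A)$. By Stokes' theorem, $\int_{S\cap B_r}\det A$ is the small signed area enclosed by $\nu(\Gamma_r)$. By the isoperimetric inequality, $J(r)=\int_{S\cap B_r}|A|^2$ satisfies
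\[
J(r)\le Cr^2+C\Big(\int_{\Gamma_r}|A|\Big)^2\le Cr^2+CrJ'(r).
\]
Hence $J(r)\le Cr^\alpha$ for some $\alpha>0$. By Morrey's inequality, the oscillation of $\nu$ on $S\cap\An_r$ is at most $C\big(\int_{S\cap B_{2r}}\rho^2|A|^4\big)^{1/4}\le Cr^{\alpha/4}$. So $\nu$ has a limit at $0$, and $S\cup\{0\}$ is a $C^1$ graph near $0$. It solves the Euler--Lagrange equation weakly across the point, so it is smooth.

Two such graphs would be ordered and would touch only at $0$, contrary to the strong maximum principle. Hence there is only one annulus, and $\overline\Sigma$ is smooth and embedded. A point has zero capacity on a smooth surface, so stability extends across it.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:count}]
Let $\mathcal S'\subset\mathcal S$ be the closed set of points near which $\overline\Sigma$ is not a smooth embedded surface. If $\mathcal S'\ne\emptyset$, it has an isolated point $x_*$ by Baire's theorem. Compact countable sets have zero capacity, so the smooth stationary surface $(\overline\Sigma\cap\mathcal O)\setminus\mathcal S'$ has finite index. It is then stable in a punctured ball about $x_*$, since otherwise there would be infinitely many negative directions with disjoint supports. Theorem \ref{thm:main} gives $x_*\notin\mathcal S'$, a contradiction.
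\end{proof}

\appendix
\section{Auxiliary lemmas}\label{app}

The Hardy inequality in the first lemma is \cite[Lemma A.2]{DHW}.

\begin{lemma}\label{lem:hardy}
We have $\hau^2(\Sigma\cap B_{3/2})<\infty$. If $\varphi,\rho\nabla\varphi\in L^2(\Sigma)$ and $\varphi$ vanishes outside $B_{3/2}$, then $\int_\Sigma\varphi^2\le C\int_\Sigma\rho^2|\nabla\varphi|^2$.
\end{lemma}

\begin{proof}
Let $\xi=D_\nu F(x,\nu)$. For an ambient field $X$, the field $W_X=FX-(X\cdot\nu)\xi$ is tangent to $\Sigma$. By \eqref{eq:EL},
\[
\Div_\Sigma W_X=F\Div X-\nu\cdot(DX)\xi+X\cdot D_xF .
\]
Take $X=\int_{\mathbb S^2}(x\cdot e-\tau)_+D_\nu F(x,e)\,de$, which vanishes on $B_\tau$, and put $a=(1-\tau/\rho)_+$. Evenness and ellipticity give $|\xi\cdot e|\le F(x,e)-|\nu\wedge e|^2/C$. The cap $\{e:x\cdot e>\tau\}$ has area $2\pi a$. Therefore
\[
\Div_\Sigma W_X\ge\frac1C\int_{\{x\cdot e>\tau\}}|\nu\wedge e|^2\,de-C\eps a^2\ge\frac{a^2}C .
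\]
Integrate this against a cutoff in $C^1_c(B_2)$ equal to $1$ on $B_{3/2}$, and let $\tau\to0$. This shows that the area is finite.

For $X=x$ we have $\Div_\Sigma W_X\ge1/C$ and $|W_X|\le C\rho$. Integration against $\varphi^2$ proves the inequality when $\varphi$ vanishes near $0$. Cutting off a general $\varphi$ at radius $\tau$ produces an error that tends to zero with $\int_{\Sigma\cap B_\tau}\varphi^2$.
\end{proof}

The next lemma is a quantitative form of the fact that sheets cannot cross. We use the notation of Section \ref{sec:count}, and we set $V=|v|+|A|$.

\begin{lemma}\label{lem:cross}
For every $c>0$ there is $R=R(c)$ with the following property. Every ball $B_\tau(x_0)$ contains a set $\mathcal Z$ such that $|\theta|<c$ for all pairs in $\Sigma\cap B_\tau(x_0)\setminus\mathcal Z$, and
\[
\mu(\mathcal Z)\le R\tau\int_{B_{R\tau}(x_0)\cap\{R\tau V\ge1\}}V\,d\mu .
\]
\end{lemma}

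\begin{proof}
Translate and dilate so that the ball is $B_1$, and let $\mathsf I$ denote the integral on the right. Cover $\mathbb S^2/\pm$ by finitely many caps of a small radius $\kappa=\kappa(c)$. The \emph{mass} of a cap is the $\mu$-measure of the points of $B_1$ with normal in that cap. We claim that of two caps with centers at distance at least $c/4$, one has mass at most $C_c\mathsf I$. The lemma follows by letting $\mathcal Z$ correspond to all caps at such a distance from the heaviest one.

Choose linear coordinates $(z_1,z_2,z_3)$, with distortion at most $C_c$, in which $B_1\subset[-1,1]^3$ and the two central planes are $\{z_3=\pm z_1\}$. For small $\kappa$, the planes with normals in the doubled caps have slopes within $\frac1{10}$ of $(\pm1,0)$. For $\mathsf z\in\R^2$, let $\mathsf D(\mathsf z)$ be the sum of $gV\mathbf 1_{\{RV\ge1\}}$ over the points of $\Sigma\cap B_R$ above $\mathsf z$ with normal in a doubled cap. Then $\int\mathsf D\le C_c\mathsf I$. Choose $a\in[-1,1]$ so that $\Gamma=[-9,9]\times\{a\}$ satisfies $\int_\Gamma\mathsf D\le C_c\mathsf I$. For $\mathsf z\in[-1,1]^2$, consider the tree $\Gamma_{\mathsf z}=\Gamma\cup(\{\mathsf z_1\}\times[-1,1])$.

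Let $x\in\Sigma\cap B_1$ lie above $\mathsf z$, with $g(x)>0$ and normal in one of the two caps. Lift $\Gamma_{\mathsf z}$ to $\Sigma$, starting from $x$. Call $x$ \emph{persistent} if the whole tree lifts, with $g\ge g(x)/2$ and with the normal staying in the doubled cap. Persistent lifts for the two caps would meet above $\Gamma$, by the intermediate value theorem, with different tangent planes. Since $\Sigma$ is embedded, one of the caps has no persistent point.

For a point $x$ belonging to that cap, follow the lift until one of the two conditions is about to fail. This is possible because $\spt g$ is compact. We obtain an arc of length at most $C_c$ on which $g\ge g(x)/2$ and $\int V\ge\kappa$. For large $R$, it follows that $g(x)\le C_c\int gV\mathbf 1_{\{RV\ge1\}}$ along the arc. Arcs starting from different points above $\mathsf z$ are disjoint, by uniqueness of lifts. So the sum of $g(x)$ over these points is at most $C_c\int_{\Gamma_{\mathsf z}}\mathsf D$. Integration in $\mathsf z$ proves the claim.
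\end{proof}

The third lemma is the usual energy increment argument, compare \cite{LS}. Norms and scalar products are those of $L^2(\mu)$, and $\mathcal E=1$.

\begin{lemma}\label{lem:reg}
Let $\gamma_1\in(0,1)$ and $\Lambda:\mathbb N\to\mathbb N$. There are $j\le j_0(\gamma_1,\Lambda)$ and $\bar U\in\mathcal C_j$ with $\|\bar U\|\le1$ such that
\[
|(U-\bar U,\Xi)|\le\gamma_1(1+\|\Xi\|^2)\qquad\text{for all }\Xi\in\mathcal C_{\Lambda(j)} .
\]
\end{lemma}

\begin{proof}
Put $j_1=1$ and $j_{n+1}=j_n+\Lambda(j_n)$. The distances $d_n$ from $U$ to $\mathcal C_{j_n}$ are nonincreasing and at most $1$. So $d_n^2-d_{n+1}^2\le\gamma_1^2$ for some $n\le1+\gamma_1^{-2}$. The set $\mathcal C_{j_n}$ is convex, compact in $L^2(\mu)$, and contains $0$. Let $\bar U$ be its nearest point to $U$, so that $\|\bar U\|\le1$. Since $\bar U\pm\gamma_1\Xi\in\mathcal C_{j_{n+1}}$, we have $\|U-\bar U\mp\gamma_1\Xi\|^2\ge d_n^2-\gamma_1^2$. Expanding the square gives the claim.
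\end{proof}

\begin{lemma}\label{lem:prim}
If $\Phi$ is a kernel of order $n\ge0$ with $[\Phi]=0$, then $\Phi=\Div_yY$ for a kernel $Y\perp\nu$ of order $n-1$.
\end{lemma}

\begin{proof}
Write $y=z\nu+\xi$ with $\xi\perp\nu$, and regard $\Phi$ as a function of $\xi$. The field $\xi\int_0^\infty\tau\Phi(\tau\xi)\,d\tau$ has the form $a(\arg\xi)\,\xi/|\xi|^2$, with $\int_0^{2\pi}a=[\Phi]=0$. It is therefore the rotated gradient $D_\xi^\perp\mathsf A$ of a function $\mathsf A$ of $\arg\xi$ with mean zero. Let $\zeta$ be a smooth function of $|\xi|/(s^2\rho^2+z^2)^{1/2}$, equal to $0$ on $[0,\frac12]$ and to $1$ on $[1,\infty)$. Then
\[
Y=\xi\int_0^1\tau\Phi(\tau\xi)\,d\tau-D_\xi^\perp(\zeta\mathsf A)
\]
satisfies $\Div_yY=\Phi$. Where $|\xi|^2\le4(s^2\rho^2+z^2)$, the required bounds follow from this formula. Elsewhere they follow from $Y=-\xi\int_1^\infty\tau\Phi(\tau\xi)\,d\tau$.
\end{proof}

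\begin{thebibliography}{99}

\bibitem{All74} W.~K. Allard, \emph{A characterization of the area integrand}, Symposia Mathematica XIV, Academic Press, 1974, 429--444.

\bibitem{All83} W.~K. Allard, \emph{An a priori estimate for the oscillation of the normal to a hypersurface whose first and second variation with respect to an elliptic integrand is controlled}, Invent. Math. 73 (1983), 287--331.

\bibitem{BK} R.~Bamler and B.~Kleiner, \emph{On the multiplicity one conjecture for mean curvature flows of surfaces}, arXiv:2312.02106.

\bibitem{DD} G.~De Philippis and A.~De Rosa, \emph{The anisotropic min-max theory: existence of anisotropic minimal and CMC surfaces}, Comm. Pure Appl. Math. 77 (2024); arXiv:2205.12931.

\bibitem{DDL} G.~De Philippis, A.~De Rosa and Y.~Li, \emph{Existence and regularity of min-max anisotropic minimal hypersurfaces}, arXiv:2409.15232.

\bibitem{DH} A.~De Rosa and A.~Halavati, \emph{The anisotropic Weyl law and Grassmannian equidistribution}, arXiv:2610.18599.

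\bibitem{DHW} A.~De Rosa, A.~Halavati and L.~Wang, \emph{Min-max construction of anisotropic minimal surfaces with genus bound}, arXiv:2606.30098.

\bibitem{DL} R.~J. DiPerna and P.-L. Lions, \emph{Ordinary differential equations, transport theory and Sobolev spaces}, Invent. Math. 98 (1989), 511--547.

\bibitem{GL} R.~Gulliver and H.~B. Lawson, \emph{The structure of stable minimal hypersurfaces near a singularity}, Proc. Sympos. Pure Math. 44 (1986), 213--237.

\bibitem{JZ} X.~Jiao and W.~Zou, \emph{Morse index and multiplicity one in one-parameter anisotropic min--max theory}, arXiv:2612.00891.

\bibitem{Led} F.~Ledrappier, \emph{Positivity of the exponent for stationary sequences of matrices}, Lyapunov Exponents, Lecture Notes in Math. 1186, Springer, 1986, 56--73.

\bibitem{LS} L.~Lov\'asz and B.~Szegedy, \emph{Szemer\'edi's lemma for the analyst}, Geom. Funct. Anal. 17 (2007), 252--270.

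\bibitem{MPR} W.~H. Meeks III, J.~P\'erez and A.~Ros, \emph{Local removable singularity theorems for minimal laminations}, J. Differential Geom. 103 (2016), 319--362.

\bibitem{Sim83} L.~Simon, \emph{Lectures on Geometric Measure Theory}, Australian National University, 1983.

\bibitem{Sim93} L.~Simon, \emph{Existence of surfaces minimizing the Willmore functional}, Comm. Anal. Geom. 1 (1993), 281--326.

\bibitem{White} B.~White, \emph{Curvature estimates and compactness theorems in $3$-manifolds for surfaces that are stationary for parametric elliptic functionals}, Invent. Math. 88 (1987), 243--256.

\end{thebibliography}

\end{document}
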